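\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\frq}{{\mathfrak q}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rec}{rec}
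\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nm}{Nm}

\title[The Hasse principle for K3 quotients of products of CM curves]{The Hasse principle for K3 quotients of products of CM curves of genus one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{11G35 (primary), 11G05, 14J28, 11N32 (secondary)}

\begin{document}

\begin{abstract}
Let $f$ and $g$ be irreducible binary cubic forms over $\bbQ$. The K3 surface $z^3=f(x)g(y)$ is birational to a quotient of a product of two genus one curves with complex multiplication by $\bbZ[\zeta_3]$. Using the recently announced $3$-converse theorem for elliptic curves, we show that the Brauer--Manin obstruction is the only obstruction to the Hasse principle on this surface, unless the product of the two discriminants has a special shape. For given $f$ and $g$, this excludes at most nine of the infinitely many cubic twists. There is no hypothesis on reduction types or root numbers, and diagonal forms are allowed. At most one Brauer class, of order $3$, is needed, and we give examples where it obstructs the Hasse principle.
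\end{abstract}

\maketitle

\section{Introduction}

For a smooth projective variety $X$ over $\bbQ$, global reciprocity confines the rational points to the Brauer--Manin set:
\[X(\bbQ)\subset X(\bbA_\bbQ)^{\Br(X)}\subset X(\bbA_\bbQ).\]
Skorobogatov \cite{Sko09} conjectured that on a K3 surface the first set is dense in the second. In particular, a K3 surface with non-empty Brauer--Manin set should have a rational point.

Much is known about the middle term for surfaces built from curves with complex multiplication. Newton \cite{Newton} determined the transcendental Brauer group of the square of an elliptic curve with complex multiplication by a maximal order, and the Brauer--Manin set of the Kummer surface $z^2=(x^3+2)(y^3+2)$. Much less is known about the existence of rational points. The available results go back to a method of Swinnerton-Dyer \cite{CTSSD,SD}, and they assume the finiteness of Tate--Shafarevich groups and sometimes Schinzel's hypothesis. Kummer surfaces were treated by Skorobogatov and Swinnerton-Dyer \cite{SSD}, Harpaz and Skorobogatov \cite{HS}, Harpaz \cite{Harpaz} and Morgan \cite{Morgan}. Colliot-Th\'el\`ene and Skorobogatov \cite{CTS26} have pointed out that several such results become unconditional in view of the Selmer converse theorem announced in \cite{OAI}. These theorems on Kummer surfaces require places of prescribed bad reduction. One reason is that the method finds points on two twisted curves at once, and needs both to have odd rank. For recent work on $p$-adic density, see \cite{KNS}.

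In this paper, we prove the existence part of Skorobogatov's conjecture, with no local hypotheses, for all but a sparse set of members of a natural family. Let $f$ and $g$ be binary cubic forms over $\bbQ$ with non-zero discriminants $\Delta_f$ and $\Delta_g$. Let $X$ be the minimal desingularisation of the triple cover
\begin{equation}\label{eq:X}
z^3=f(x_0,x_1)\,g(y_0,y_1)
\end{equation}
of $\bbP^1\times\bbP^1$. This is a K3 surface. It is birational to the quotient by $\mu_3$ of the product of the curves $z^3=f$ and $z^3=g$, and over $\overline\bbQ$ it has a rational map of degree $2$ onto Newton's Kummer surface \cite{SI}. A rational root of $f$ or $g$ gives a copy of $\bbP^1_\bbQ$ in $X$, so we assume throughout that $f$ and $g$ are irreducible.

Put $D=\Delta_f\Delta_g$, and let $N_0$ be the splitting field of $fg$ over $\bbQ(\zeta_3)$. We call $(f,g)$ \emph{special} if
\[D\text{ is a square in }\bbQ(\zeta_3)\quad\text{and}\quad D\text{ is a cube in }N_0.\]
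If neither form defines a pure cubic field, this says that $D$ or $-27D$ is a sixth power in $\bbQ$. In all cases, $(ef,g)$ is special for at most nine classes $e\in\bbQ^\times/\bbQ^{\times3}$; see Lemma \ref{independence}.

\begin{theorem}\label{thm:main}
Suppose that $(f,g)$ is not special. If $X(\bbA_\bbQ)^{\Br(X)}\neq\emptyset$, then $X(\bbQ)\neq\emptyset$. Moreover, $X(\bbQ)$ is then Zariski dense in $X$ and dense in $X(\bbR)$.
\end{theorem}

Theorem \ref{thm:precise} is more precise. It shows that a single explicit algebraic class $\cA$ with $3\cA=0$ decides whether $X$ has a rational point, and it includes approximation of the $x$-coordinate. Often no class is needed at all.

\begin{theorem}\label{thm:HP}
The surface $X$ satisfies the Hasse principle in each of the following cases:
\begin{enumerate}
\item $(f,g)$ is not special and $D$ is not a square in $\bbQ$;
\item $f$ and $g$ define isomorphic cubic fields.
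\end{enumerate}
\end{theorem}

When $D$ is a square, as it is for all diagonal forms, the class $\cA$ cannot be dispensed with.

\begin{theorem}\label{thm:failure}
For a set of primes $p$ of positive density, the K3 surface
\[z^3=p\,(x^3-17\cdot53)(y^3-17\cdot53^2)\]
has points everywhere locally but has empty Brauer--Manin set.
\end{theorem}

One input to Theorems \ref{thm:main} and \ref{thm:HP} is at present a preprint. It is the case $p=3$ of the main theorem of \cite{OAI}; see also \cite{Notes}.

\begin{theorem}[\cite{OAI}]\label{converse}
Let $E/\bbQ$ be an elliptic curve whose $3^\infty$-Selmer group has $\bbZ_3$-corank at most $1$. Then the Tate--Shafarevich group $\Sha(E)$ is finite.
\end{theorem}

We use it only in Proposition \ref{criterion}, where finiteness of $\Sha(E)[3^\infty]$ for curves with $j=0$ would serve equally well. We do not settle the special pairs with distinct cubic fields (see Remark \ref{rem:special}), and we do not prove weak approximation.

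The proof looks for $x$ such that the curve $z^3=f(x)g(y)$ has a rational point. The other curve in the product then has a point by construction, so its root number plays no role. For diagonal forms the Selmer groups of the $3$-isogenies can be unavoidably large, so we must also control the Cassels--Tate pairing. As in the work of Smith \cite{Smith}, Harpaz \cite{Harpaz} and Morgan \cite{Morgan} on quadratic twists, this pairing is governed by Frobenius elements in non-abelian extensions. The theorem of Heath-Brown and Moroz \cite{HBM} on prime values of $f$, applied to fibrations in \cite{HW}, does not control such elements. We use values with at least two large prime factors instead, and find them by a simple form of Heath-Brown's bilinear argument \cite{HB}.

Section \ref{Selmer} contains the Selmer group computations, and Section \ref{Brauer} constructs $\cA$. Section \ref{values} produces values of $f$ with prescribed Frobenius elements. Theorem \ref{thm:main} is proved in Section \ref{points}, and Theorems \ref{thm:HP} and \ref{thm:failure} in Section \ref{examples}.

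\subsection{Notation}
By scaling the variables and moving a constant from $f$ to $g$, we may assume that $g$ has integer coefficients and that $f=\Nm(x_0-\theta x_1)$ for an algebraic integer $\theta$.

\smallskip
\begin{tabular}{ll}
$F$ & the cubic field $\bbQ(\theta)$\\
$\Pi_v$ & the plane $\bbQ_v+\bbQ_v\theta$ in $F\otimes\bbQ_v$\\
$N_1$ & the splitting field of $f$ over $\bbQ(\zeta_3,\sqrt{\Delta_g})$\\
$\Gamma_k$ & the absolute Galois group of a field $k$\\
$\rec$ & the reciprocity map of $F$, sending uniformisers to Frobenius\\
$\Sigma_0$ & a finite set of places containing $\infty$ and the primes dividing $6D$\\
$C_t$ & the plane cubic $z^3=t\,g(y_0,y_1)$\\
$\pi$ & the morphism $X\to\bbP^1$ given by $x$, with smooth fibres $C_{f(x)}$\\
$M_f$, $M$ & the twists of $\bbZ/3$ by $\bbQ(\sqrt{\Delta_f})$ and $\bbQ(\sqrt{\Delta_g})$\\
$W^*$ & the dual $\Hom(W,\mu_3)$ of a Galois module $W$ of order $3$.
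\end{tabular}
\smallskip

The roots of $f$ form a torsor under $M_f$, and those of $g$ a torsor under $M$. Their classes $\alpha_f\in H^1(\bbQ,M_f)$ and $\alpha_g\in H^1(\bbQ,M)$ are non-zero. Whenever $W\cong M_f$, we regard $\alpha_f$ as an element of $H^1(\bbQ,W)$, and likewise for $\alpha_g$. We have $M_f\cong M$ if and only if $D$ is a square, and $M_f\cong M^*$ if and only if $-3D$ is a square. The two cubic fields are isomorphic if and only if $M_f\cong M$ and $\alpha_f=\pm\alpha_g$.

We identify $W\otimes W$ with $\bbZ/3$ by $w\otimes w\mapsto1$ for $w\ne0$. This also identifies $\mu_3\otimes W$ with $W^*$.

\section{Selmer group computations}\label{Selmer}

\subsection{Preliminaries}
For a module $W$ of order $3$, let $Z_W\subset H^1(\bbQ,W)$ be the span of whichever of $\alpha_f$ and $\alpha_g$ lie in that group.

\begin{lemma}\label{independence}
Let $W$ run through pairwise non-isomorphic modules of order $3$ split by $N_0$, and let $U_W\subset H^1(\bbQ,W)$ be finite subgroups. The kernel of restriction from $H^1(\bbQ,W)$ to $N_0$ is $Z_W$, and the evaluation map
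\[\Gamma_{N_0}\to\bigoplus_W\Hom(U_W/(U_W\cap Z_W),W)\]
is surjective. The same holds for $N_1$, with $\alpha_g$ omitted from the definition of $Z_W$.
\end{lemma}

\begin{proof}
The Sylow $3$-subgroup $S$ of $\Gal(N_0/\bbQ)$ is normal, and $(\alpha_f,\alpha_g)$ embeds it in the semisimple module $M_f\oplus M$. Hence the kernel of restriction, which is $\Hom_{\Gamma_\bbQ}(S,W)$, equals $Z_W$. Since $W$ has dimension one, $\Gamma_{N_0}$ therefore surjects onto each summand. Its image is a $\Gamma_\bbQ$-submodule and the summands are isotypic of distinct types, so the image is everything. The proof for $N_1$ is the same.
\end{proof}

In particular, $D$ is a cube in $N_0$ if and only if its class lies in $Z_{\mu_3}$.

The Jacobian of $C_t$ is $E_t:y^2=x^3+16\Delta_gt^4$. Differences of the three points of $C_t$ with $z=0$ form the subgroup of $E_t$ generated by the points with $x=0$. We identify this subgroup with $M$, so that $\alpha_g$ maps to the class of $C_t$ in $H^1(\bbQ,E_t)$. The quotient $E'_t=E_t/M$ is $y^2=x^3-432\Delta_gt^4$, and the dual isogeny has kernel $M^*$.

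From now on $W$ denotes $M$ or $M^*$; these modules are not isomorphic. Write $\phi:A\to A'$ for the isogeny with kernel $W$, so that $\{A,A'\}=\{E_t,E_t'\}$. Let $L_v(W,t)$ be the image of $A'(\bbQ_v)$ in $H^1(\bbQ_v,W)$. It depends only on the class of $t$ in $\bbQ_v^\times/\bbQ_v^{\times3}$, and it is the annihilator of $L_v(W^*,t)$. These local conditions define the Selmer group $\Sel_W(t)$.

The dual of $\phi$ gives an exact sequence
\begin{equation}\label{extension}
0\to W^*\to A'[3]\to W\to0.
\end{equation}
On $y^2=x^3+16\delta$, the three subgroups of order $3$ not supported on $x=0$ have $x$-coordinates $-4\sqrt[3]{\delta}$. So the class of \eqref{extension} in $H^1(\bbQ,\mu_3)$ is $(\Delta_gt)^{\pm1}$, with a sign independent of $t$.

\begin{lemma}\label{local}
Let $p\notin\Sigma_0$ and $t\in\bbQ_p^\times$.
\begin{enumerate}
\item If $3\mid\ord_p(t)$, then $L_p(W,t)$ is the unramified subgroup and $C_t(\bbQ_p)\ne\emptyset$.
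\item If $3\nmid\ord_p(t)$, then $L_p(W,t)$ is generated by $\Delta_gt$ when $W\cong\mu_3$ over $\bbQ_p$, and is zero otherwise. It contains no non-zero unramified class.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case the curves have good reduction. In the second, inertia acts on the $3$-adic Tate module through an automorphism of order $3$. Then $A'(\bbQ_p)$ is the product of $H^0(\bbQ_p,W^*)$ and a $3$-divisible group, so $L_p(W,t)$ is the image of the connecting map of \eqref{extension}.
\end{proof}

We use Poitou--Tate duality in the following form. Let $U_W$ and $U_{W^*}$ be defined by dual local conditions, unramified at almost all primes and in particular at a finite set $T$ of primes outside $\Sigma_0$. Let $U_W^T$ be the group obtained by dropping the conditions at $T$. Then
\begin{equation}\label{PT}
U^T_W/U_W\ \text{ is dual to }\ \operatorname{coker}\Bigl(U_{W^*}\to\bigoplus_{q\in T}H^1_{\rm ur}(\bbQ_q,W^*)\Bigr).
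\end{equation}

\subsection{A criterion for a rational point}
The Cassels--Tate pairing on $\Sha(A)$ induces an alternating form $\langle\ ,\ \rangle_t$ on $\Sel_W(t)$ with values in $\bbZ/3$. Its radical $R_W(t)$ is the image of the $3$-Selmer group of $A'$; see \cite{Cassels} and \cite[\S I.6]{Milne}. Put $\varepsilon=1$ if one of $M$, $M^*$ is the trivial module $\bbZ/3$, and $\varepsilon=0$ otherwise.

\begin{proposition}\label{criterion}
Let $t\in\bbQ^\times$. Suppose that $\alpha_g\in R_M(t)$ and that
\[\dim R_M(t)+\dim R_{M^*}(t)=1+\varepsilon.\]
Then $C_t(\bbQ)$ is infinite.
\end{proposition}

\begin{proof}
Let $\rho$ be the rank of $E_t$ and $s$ the corank of $\Sha(E_t)[3^\infty]$. The dimensions of the two groups $A'(\bbQ)/\phi A(\bbQ)$ add up to $\rho+\varepsilon$. The two isogenies are surjective on the divisible parts of the Tate--Shafarevich groups, so the dimensions of their kernels there add up to $s$. Divisible elements pair trivially with everything. Hence
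\begin{equation}\label{corank}
\rho+s+\varepsilon\le\dim R_M(t)+\dim R_{M^*}(t)=1+\varepsilon.
\end{equation}
By Theorem \ref{converse}, $\Sha(E_t)$ is finite, so $\dim\Sha(E_t)[3]$ is even. The exact sequence
\[0\to M(\bbQ)\to E_t(\bbQ)[3]\to M^*(\bbQ)\to\Sel_M(t)\to\Sel_3(E_t)\to R_{M^*}(t)\to0\]
gives
\[\rho+\dim\Sha(E_t)[3]=\dim\Sel_M(t)+\dim R_{M^*}(t)-\varepsilon.\]
The right side is odd, because $R_M(t)$ has even codimension in $\Sel_M(t)$. So $\rho=1$ and \eqref{corank} is an equality. Thus $R_M(t)$ is the image of $E'_t(\bbQ)$, and $C_t$ is a trivial torsor under a curve of rank one.
\end{proof}

\subsection{Variation of the Cassels--Tate pairing}
Let $\beta,\beta'$ be cocycles of $\Gamma_\bbQ$ with values in $W$. Suppose that for each $v$ there is $t_v\in\bbQ_v^\times$ such that both classes lie in $L_v(W,t_v)$. Then $\beta\cup\beta'$ is zero in $H^2(\bbQ,\bbZ/3)$. Indeed, this can be checked locally, and $H^2(\bbQ_v,\bbZ/3)=0$ unless $\zeta_3\in\bbQ_v$. In that case $v\nmid 3$ and $L_v(W,t_v)\cong A(\bbQ_v)/\sqrt{-3}$ has dimension at most one, while the cup product is alternating.

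We may therefore choose a cochain $\gamma:\Gamma_\bbQ\to\bbZ/3$ with $d\gamma=\beta\cup\beta'$. The triple $(\beta,\beta',\gamma)$ amounts to an upper triangular representation of $\Gamma_\bbQ$ on $\bbF_3^3$. If $h,h'$ act trivially on $W$, then
\begin{equation}\label{commutator}
\gamma(hh')=\gamma(h)+\gamma(h')-\beta(h)\beta'(h'),\qquad \gamma([h,h'])=\beta(h')\beta'(h)-\beta(h)\beta'(h').
\end{equation}

\begin{proposition}\label{variation}
Suppose that $\beta,\beta',\gamma$ factor through a Galois extension unramified outside a finite set $\Sigma\supset\Sigma_0$. With a suitable normalisation of the sign of the pairing, we have
\[\langle\beta,\beta'\rangle_t=\sum_{v\in\Sigma}J_v(t)+\sum_{\substack{q\notin\Sigma\\3\nmid\ord_q(t)}}\ord_q(t)\bigl(\gamma(\sigma_q)-a_q\beta'(\sigma_q)\bigr)\]
for all $t$ with $\beta,\beta'\in\Sel_W(t)$. Here $J_v(t)$ depends only on the class of $t$ in $\bbQ_v^\times/\bbQ_v^{\times3}$, $\sigma_q$ is any Frobenius element at $q$, and $a_q\in W$ is any element with $\beta(\sigma_q)=(\sigma_q-1)a_q$.
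\end{proposition}

\begin{proof}
Split \eqref{extension} as a sequence of groups. The Galois action is then described by a cocycle $e$ with values in $\mu_3$, of class $(\Delta_gt)^{\pm1}$. The cochain $(0,\beta)$ has coboundary $e\cup\beta$, and $e\cup\beta\cup\beta'=-d(e\cup\gamma)$. For each $v$, choose a local cocycle $(b_v,\beta)$ whose class comes from $A'(\bbQ_v)/3$. The Weil pairing definition of the Cassels--Tate pairing (\cite[\S I.6]{Milne}, \cite[\S12.2]{PS}) gives
\[\langle\beta,\beta'\rangle_t=\pm\sum_v\operatorname{inv}_v(e\cup\gamma-b_v\cup\beta').\]
The term at $v$ is independent of $b_v$, since $\beta'$ annihilates $L_v(W^*,t)$. Changing the splitting by $\zeta\in\mu_3$ replaces $e$ by $e-d\zeta$ and $b_v$ by $b_v+\zeta\cup\beta$. This changes the local cocycle by the coboundary $-d(\zeta\cup\gamma)$. So, for fixed decomposition groups, the term at $v\in\Sigma$ depends only on the local class of $t$.

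Let $q\notin\Sigma$. If $3\mid\ord_q(t)$, all the cochains can be taken unramified and the term vanishes. Otherwise $\beta$ is trivial at $q$ by Lemma \ref{local}, so locally $\beta=da_q$ and we may take $b_q=e\cup a_q$. The term is then the invariant of the cup product of $e$ with the unramified character $\gamma-a_q\cup\beta'$. Up to a fixed sign, this is $\ord_q(t)$ times the value of that character at $\sigma_q$.
\end{proof}

\subsection{Pairing with $\alpha_f$}
Suppose that $W\cong M_f$. We always represent $\alpha_f$ by a cocycle vanishing on $\Gamma_F$. If $d\gamma=\alpha_f\cup\beta$, then $\gamma$ restricts to a character of $\Gamma_F$, and we can evaluate it on id\`eles of $F$. The next lemma explains the role of $D$.

\begin{lemma}\label{roots}
Let $d\gamma=\alpha_f\cup\beta$. Let $p\notin\Sigma_0$ split completely in $N_0$, and let $t\in\bbQ_p^\times$ have valuation one. Suppose that $\beta$ restricts at $p$ to $n$ times the generator $\Delta_gt$ of $L_p(W,t)$. Let $\theta_0,\theta_1,\theta_2\in\bbZ_p$ be the roots of $f(x,1)$. For each $i$, choose $x^{(i)}\equiv\theta_i\pmod p$ with $f(x^{(i)},1)=t$, and put $\xi^{(i)}=x^{(i)}-\theta\in\Pi_p$. Then
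\[\gamma(\rec\xi^{(i)})=\gamma(\rec\xi^{(0)})+i\,n\,c_p,\]
where $c_p\in\bbZ/3$ is independent of $\beta$ and $\gamma$, and $c_p\neq0$ if $D$ is not a cube modulo $p$.
\end{lemma}

\begin{proof}
Fix a decomposition group at $p$ for which $\theta=\theta_0$, and take $s\in\Gamma_\bbQ$ with $s^j\theta=\theta_j$. The local component of $\gamma|_{\Gamma_F}$ at $\theta_j$ is $\gamma_j(h)=\gamma(s^{-j}hs^j)$. By \eqref{commutator}, $\gamma_j=\gamma_0+j\psi$, where $\psi=\alpha_f(s)\beta$. View these as characters of $\bbQ_p^\times$. If $\xi=(\xi_0,\xi_1,\xi_2)$ has norm $t$, then
\[\gamma(\rec\xi)=\gamma_0(t)+\psi(\xi_1\xi_2^2).\]
Put $d_{ij}=\theta_i-\theta_j$. Modulo cubes, the values of $\xi_1\xi_2^2$ at $\xi^{(0)},\xi^{(1)},\xi^{(2)}$ are
\[d_{01}d_{02}^2,\qquad t\,d_{12}/d_{01},\qquad t^2/(d_{02}^2d_{12}).\]
They form a geometric progression with ratio $t\,d_{01}d_{02}d_{12}\equiv t/\Delta_f$. Up to a non-zero constant independent of $\beta$, the character $\psi$ is $n$ times the cubic Hilbert symbol $(\Delta_gt,\ \cdot\ )_p$. Finally,
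\[(\Delta_gt,\,t/\Delta_f)_p=(\Delta_gt,\,D^{-1})_p,\]
which is non-trivial exactly when the unit $D$ is not a cube.
\end{proof}

\section{A Brauer class on $X$}\label{Brauer}

\begin{proposition}\label{class}
Suppose that $M_f\cong M$, that $\alpha_f\ne\pm\alpha_g$, and that $\alpha_f\cup\alpha_g=0$ in $H^2(\bbQ,\bbZ/3)$. There is an algebraic class $\cA\in\Br(X)$ with $3\cA=0$ and the following properties.
\begin{enumerate}
\item On a smooth fibre $C_t$ of $\pi$ over a rational point, the class of $\cA$ in $H^1(\bbQ,\Pic\overline C_t)$ is the image of $\alpha_f$ under $M\subset\Pic\overline C_t$.
\item If $\alpha_f=\pm\alpha_g$ in $H^1(\bbQ_v,M)$, then $\cA$ is constant over $\bbQ_v$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X^\circ\subset X$ be the smooth locus of \eqref{eq:X}. It has no non-constant geometric units, so its algebraic Brauer group modulo constants is $H^1(\bbQ,\Pic\overline{X^\circ})$. Let $B_1,B_2,B_3$ be the reduced curves in $\overline{X^\circ}$ lying over the roots of $g$. Their differences are $3$-torsion in $\Pic\overline{X^\circ}$. So there is a map $I\to\Pic\overline{X^\circ}$, where $I$ is the degree zero part of $\bigoplus\bbF_3B_j$. We have an extension
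\[0\to\bbZ/3\to I\to M\to0\]
of class $\pm\alpha_g$, and restriction to a smooth fibre induces the map $I\to M$. The submodule $\bbZ/3$ corresponds to the cover of $X^\circ$ given by $\sqrt[3]{f(x,1)}$. We choose its generator so that a character $\psi$ maps to the cyclic algebra $(\psi,f(x,1))$.

By hypothesis, $\alpha_f$ lifts to a cocycle $a=(\gamma,\alpha_f)$ with values in $I$, where $d\gamma=\pm\alpha_g\cup\alpha_f$. Let $\cA_0\in\Br(X^\circ)$ have class $a$. As $\Br(\bbQ)$ is $3$-divisible, we may assume that $3\cA_0=0$. Over $F$, the cochain $\gamma$ is a character and $\cA_0=(\gamma,f(x,1))$ up to a constant. Put
\[\cA=\cA_0-\cores_{F/\bbQ}(\gamma,x-\theta).\]

We claim that $\cores_{F/\bbQ}\gamma=0$. Its image in $H^1(\bbQ,I)$ is $3a=0$, which suffices if $M(\bbQ)=0$. If $M=\bbZ/3$, then $(\alpha_g,\alpha_f,\gamma)$ defines a homomorphism to the Heisenberg group of exponent $3$. For $\sigma\notin\Gamma_F$ we get $(\cores\gamma)(\sigma)=\gamma(\sigma^3)=0$, and such $\sigma$ generate $\Gamma_\bbQ$.

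By the claim, $\cA$ is unramified along $x=\infty$. Along the curve $x=\theta$ of $X^\circ$ the function $x-\theta$ has valuation $3$, so $\cA\in\Br(X^\circ)$. Let $Y$ be a prime divisor in $X\setminus X^\circ$. The completion of $\bbQ(X)$ along $Y$ contains $F$, with $\theta$ equal to the value of $x$ on $Y$. The residues of the two terms of $\cA$ are $\ord_Y(f(x,1))\gamma$ and $\ord_Y(x-\theta)\gamma$, which are equal. By purity, $\cA\in\Br(X)$. The second term is constant on each smooth fibre, which proves (1).

For (2), let $a_0$ be the cocycle $\sigma\mapsto\sigma B_1-B_1$. It lifts $\alpha_g$ and is trivial in $H^1(\bbQ_v,\Pic\overline{X^\circ})$. Over $\bbQ_v$ we have $a=\pm a_0+\psi$ for a character $\psi$. The form $g$ has a root in each completion $F_w$ with $w\mid v$. Over $F_w$, therefore, $a_0$ is trivial and $I$ splits, whence $\gamma=\psi$. So both terms of $\cA$ equal $(\psi,f(x,1))$ up to constants.
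\end{proof}

If the hypotheses of Proposition \ref{class} fail, we put $\cA=0$. Suppose that they hold and that $\alpha_f,\alpha_g\in\Sel_M(t)$ for a fibre $C_t$. Then Manin's description of the Cassels--Tate pairing \cite[Theorem 6.2.3]{Sko01} gives
\begin{equation}\label{Manin}
\sum_v\operatorname{inv}_v\cA(P_v)=\pm\langle\alpha_f,\alpha_g\rangle_t\qquad\text{for all }(P_v)\in C_t(\bbA_\bbQ).
\end{equation}

\section{Values of $f$ with prescribed Frobenius elements}\label{values}

\begin{theorem}\label{thm:values}
Let $N/\bbQ$ be a finite Galois extension containing $F$, unramified outside a finite set $\Sigma\supset\Sigma_0$, and let $G=\Gal(N/F)$. For $v\in\Sigma$, let $\xi_v\in\Pi_v$ be invertible. Let $r\ge2$, and let $\sigma_1,\dots,\sigma_r\in G$ satisfy
\begin{equation}\label{reciprocity}
\sigma_1\cdots\sigma_r\prod_{v\in\Sigma}\rec\xi_v=1\quad\text{in }G^{\rm ab}.
\end{equation}
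Then there exist $x_0,x_1\in\bbQ$ with the following properties.
\begin{enumerate}
\item $x_0-\theta x_1$ is arbitrarily close to $\xi_v$ for all finite $v\in\Sigma$, and a positive multiple of it is arbitrarily close to $\xi_\infty$.
\item $(x_0-\theta x_1)\cO_{F,\Sigma}=\frq_1\cdots\frq_r$, where the $\frq_i$ are primes of degree one above distinct rational primes, and $\sigma_i$ is a Frobenius element of $\frq_i$.
\end{enumerate}
\end{theorem}

\subsection{Preliminaries}
We may add a prime $v$ to $\Sigma$ by putting $\xi_v=1$. We may also choose $\frq_3,\dots,\frq_r$ by Chebotarev's theorem and add the primes below them to $\Sigma$, with local elements of valuation one at $\frq_i$ and zero at the other primes. So we assume that $r=2$ and that $\rec$ maps $\prod_{v\in\Sigma}(F\otimes\bbQ_v)^\times$ onto $G^{\rm ab}$. By \eqref{reciprocity}, we can write $(\xi_v)=u_1u_2$ with $\sigma_i\rec u_i=1$.

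Put $R=\bbZ[\theta]$, and let $\xi\cdot\eta$ be the coefficient of $\theta^2$ in $\xi\eta$. This pairing is perfect on $R$. Using dual bases for the two variables, we regard it as the usual scalar product on $\bbZ^3$. We have $u_1\cdot u_2=0$ at each $v\in\Sigma$. Multiplying each $u_i$ by a positive rational $\Sigma$-unit is harmless, so we assume that it is a primitive vector of $R\otimes\bbZ_v$ for every finite $v\in\Sigma$. Let $m$ be a large power of the product of these primes. It is enough to find $\xi,\eta\in R$ with
\[\xi\cdot\eta=0,\qquad\xi\equiv u_1,\quad\eta\equiv u_2\pmod m,\]
which have directions close to $u_{1,\infty}$ and $u_{2,\infty}$ and generate suitable primes.

For $p\nmid m$, let $\rho_p=\#(R/p)^\times/p^3$. Put $w_p(\xi)=\rho_p^{-1}-1$ if $\xi$ is a unit modulo $p$, and $w_p(\xi)=-1$ otherwise. Then $|w_p|\le1$, the mean of $w_p$ is zero, and its mean square is $O(1/p)$. Put $w_q=\prod_{p\mid q}w_p$ if $q$ is squarefree and prime to $m$, and $w_q=0$ otherwise.

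Let $\Omega$ be a small ball around $u_{1,\infty}$. In this section $A$ is a large real number and $\cL=\log A$. Let $\mathcal C$ be the set of $\xi\in R\cap A\Omega$ with $\xi\equiv u_1\pmod m$. Put $a(\xi)=\log\Nm\frq$ if $\xi\in\mathcal C$ generates a degree one prime $\frq$ of $\cO_{F,\Sigma}$ with Frobenius element $\sigma_1$, and $a(\xi)=0$ otherwise. Implied constants may depend on all the data fixed before $A$.

\begin{lemma}\label{SW}
There is $\kappa>0$ with the following property. For any fixed $C$, any $d\le\cL^C$, any $b\equiv u_1\pmod m$ and any convex set $\cK\subset A\Omega$,
\[\sum_{\xi\in\cK,\ \xi\equiv b\ (md)}a(\xi)=\frac{\kappa\vol(\cK)}{(md)^3}\sum_{q\mid d}w_q(b)+O(A^3\cL^{-C}).\]
\end{lemma}

\begin{proof}
Without the Frobenius condition, this is Mitsui's Siegel--Walfisz theorem \cite{Mitsui}. It is obtained by expanding the conditions on $\xi$ in Hecke characters $\psi$ of $F$ and applying the prime ideal theorem for characters of conductor and frequency at most $\cL^{O(1)}$. The trivial character gives the main term.

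The Frobenius condition is inserted by Deuring's reduction. Let $L$ be the fixed field of $\sigma_1$. Up to a positive constant factor and the negligible contribution of primes of higher degree, the sum of $\psi(\frq)\log\Nm\frq$ over primes with Frobenius element $\sigma_1$ and norm in a given range is
\[\sum_\chi\overline\chi(\sigma_1)\sum_{\mathfrak Q}\chi(\mathfrak Q)\,\psi(\Nm_{L/F}\mathfrak Q)\log\Nm\mathfrak Q.\]
Here $\chi$ runs over the characters of $\Gal(N/L)$ and $\mathfrak Q$ over the primes of $L$ in that range. The same prime ideal theorem, over $L$, bounds the inner sum unless $\chi\cdot(\psi\circ\Nm_{L/F})$ is trivial. This happens for some $\chi$ exactly when $\psi$ is a character of $G$. Since $\sigma_1\rec u_1=1$, each of these finitely many characters takes the value $\psi(\sigma_1)$ on all the ideals generated by elements of $\mathcal C$. So each contributes the same positive multiple of Mitsui's main term.
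\end{proof}

Set
\[Q=\cL^2,\qquad Y=\cL^{20},\qquad Z=\cL^{60},\qquad B=A^2/Y.\]
Put $a^\sharp=\kappa\sum_{q\le Q}w_q$ on $\mathcal C$ and $a^\sharp=0$ elsewhere, and let $h=a-a^\sharp$. Then $|h|\ll\cL^2$. Counting lattice points evaluates the sums of $a^\sharp$. In the setting of Lemma \ref{SW} we obtain
\begin{equation}\label{hmean}
\sum_{\xi\in\cK,\ \xi\equiv b\ (md)}h(\xi)=\frac{\kappa\vol(\cK)}{(md)^3}\,r_d(b)+O(A^3\cL^{-C}),\qquad r_d=\sum_{q\mid d,\ q>Q}w_q.
\end{equation}

\subsection{The bilinear estimate}

\begin{lemma}\label{bilinear}
With $\eta$ running over the primitive vectors of length at most $B$,
\[\sum_\eta\Bigl|\sum_{\xi\cdot\eta=0}h(\xi)\Bigr|^2=o\Bigl(\frac{A^6}{Y\cL}\Bigr).\]
\end{lemma}

\begin{proof}
The sum is $\sum h(\xi)h(\xi')\nu(\xi,\xi')$, where $\nu(\xi,\xi')$ counts the $\eta$ orthogonal to both $\xi$ and $\xi'$. If $\xi$ and $\xi'$ are multiples of one primitive vector $\xi_0$, then $\nu\ll B^2/|\xi_0|$. Parallel pairs therefore contribute
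\[\ll\cL^4\sum_{|\xi_0|\ll A}A^2B^2|\xi_0|^{-3}\ll A^6\cL^5/Y^2.\]

For any other pair, let $n$ be the greatest common divisor of the coordinates of the vector product $\xi\times\xi'$. The only candidates for $\eta$ are $\pm(\xi\times\xi')/n$, so
\begin{equation}\label{nu}
\nu(\xi,\xi')=2\sum_{ke\mid n}\mu(e)\,\mathbf 1\bigl[\,|\xi\times\xi'|\le Bk\,\bigr].
\end{equation}
Let $\eta$ be primitive. If the lattice $\eta^\perp$ contains two independent vectors of length $O(A)$, then it contains $O(A^2/|\eta|)$ vectors of such length. So the number of pairs with $n>T$ is
\[\ll\sum_{|\eta|\ll A^2/T}A^4|\eta|^{-2}\ll A^6/T.\]
The sum \eqref{nu} has $O(n^{1/2})$ terms. By dyadic summation, discarding those with $ke>Z$ costs $O(A^6\cL^4Z^{-1/2})$. In the truncated sum we may put back the parallel pairs, at a cost of $A^3\cL^{O(1)}$.

Fix $k$ and $e$ with $d=ke\le Z$. For fixed $\xi'$, the conditions $d\mid\xi\times\xi'$ and $|\xi\times\xi'|\le Bk$ restrict $\xi$ to certain classes modulo $d$ and to a convex set. The same holds with the variables exchanged. We can therefore apply \eqref{hmean} to each variable in turn, with negligible total error. The region for $(\xi,\xi')$ has volume $\ll A^6\min(1,d^2/Y^2)$. For $b$ modulo $d$, exactly $d\gcd(b,d)^2$ classes $b'$ satisfy $b\times b'\equiv0$. Using $2|r_d(b)r_d(b')|\le r_d(b)^2+r_d(b')^2$, we see that the main term is
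\[\ll A^6\min(d^{-2},Y^{-2})\ \mathbb E_b\bigl[\gcd(b,d)^2r_d(b)^2\bigr],\]
where $\mathbb E_b$ is the mean over $b$ modulo $d$.

By the Cauchy--Schwarz inequality, $r_d^2\le\tau(d)\sum_{q\mid d,\,q>Q}w_q^2$, where $\tau$ is the divisor function. The mean of $\gcd(b,d)^2w_q(b)^2$ is a product over the primes $p\mid d$. Since $p^j\mid b$ with probability $p^{-3j}$, the factor at $p$ is at most $2$ if $p\nmid q$ and is $O(1/p)$ if $p\mid q$. So the mean in the last display is $\ll\tau(d)^{O(1)}/Q$. Summing over $k$ and $e$ gives $O(A^6Y^{-1+1/40}Q^{-1})$. All these bounds are $o(A^6\cL^{-21})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:values}]
Scale $u_{2,\infty}$ to have length $1/2$, and let $\Omega'$ be a ball around it. Take $\Omega'$ so small that the plane orthogonal to any of its points meets $\Omega$ in a disc of area $\gg1$. By Lemma \ref{SW} for $u_2$ and $\sigma_2$, there are $\gg B^3/\cL$ elements $\eta\in R\cap B\Omega'$ with $\eta\equiv u_2\pmod m$ which generate a degree one prime with Frobenius element $\sigma_2$. They are primitive. The number of them orthogonal to a non-zero integer vector of length at most $B^{1/2}/\cL$ is
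\[\ll\sum_{0<|\xi_0|\le B^{1/2}/\cL}B^2/|\xi_0|\ll B^3/\cL^2.\]
Let $\cB$ be the set of the remaining ones, so that $\#\cB\gg B^3/\cL$.

Fix $\eta\in\cB$. Modulo any integer, the lattice $\eta^\perp$ surjects onto the solutions of $\xi\cdot\eta\equiv0$. In particular, it meets the class of $u_1$ modulo $m$. Let $S\gg A^2$ be the area in which its real span meets $A\Omega$. Each coset of $mq\,\eta^\perp$ in $\eta^\perp$ has
\[\frac{S}{|\eta|(mq)^2}+O(Y^{1/2}\cL)\]
points in $A\Omega$. For $p\le Q$ with $p\nmid m$, the element $\eta$ is a unit modulo $p$, and $\eta^\perp$ reduces to $\eta^{-1}(\bbF_p+\bbF_p\theta)$. If $f$ has $\nu_p$ roots modulo $p$, the mean $\omega_p$ of $w_p$ on this plane is given by
\[1+\omega_p=\rho_p^{-1}\Bigl(1-\frac{1+\nu_p(p-1)}{p^2}\Bigr).\]
This is positive, independent of $\eta$, and equal to $1+O(p^{-2})$. Hence
\[\sum_{\xi\cdot\eta=0}a^\sharp(\xi)=\frac{\kappa S}{|\eta|m^2}\Bigl(\prod_{p\nmid m}(1+\omega_p)+o(1)\Bigr)+O(Q^3Y^{1/2}\cL)\gg Y.\]

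Suppose that $a$ vanished on $\eta^\perp$ for all $\eta\in\cB$. The sum in Lemma \ref{bilinear} would then be $\gg B^3Y^2/\cL=A^6/(Y\cL)$, which is false for large $A$. So there are $\eta\in\cB$ and $\xi\in\eta^\perp$ with $a(\xi)\ne0$. The two primes have norms of orders $A^3$ and $B^3$, so they lie above distinct rational primes. We take $x_0-\theta x_1=\xi\eta$.
\end{proof}

\section{Rational points on $X$}\label{points}

This section is devoted to the following result.

\begin{theorem}\label{thm:precise}
Suppose that $(f,g)$ is not special, and let $(P_v)\in X(\bbA_\bbQ)$ be orthogonal to $\cA$. Then there is $x\in\bbP^1(\bbQ)$, arbitrarily close to $\pi(P_v)$ at any given finite set of places, such that $\pi^{-1}(x)$ has infinitely many rational points.
\end{theorem}

Theorem \ref{thm:main} follows at once. Indeed, $P_\infty$ can be chosen freely because $3\cA=0$. Moreover, $C_t(\bbR)$ is a circle, so $C_t(\bbQ)$ is dense in it whenever it is infinite.

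Enlarge $\Sigma_0$ so that it contains the given places and $\cA$ vanishes on $X(\bbQ_v)$ for all $v\notin\Sigma_0$. After a small perturbation, the points $P_v$ with $v\in\Sigma_0$ lie on smooth fibres. Call an id\`ele $\xi=(\xi_v)$ of $F$ \emph{admissible} if
\begin{itemize}
\item $\xi_v\in\Pi_v$ for all $v$, and $\xi_v=1$ for almost all $v$;
\item for $v\in\Sigma_0$, $\xi_v=x_0-\theta x_1$ with $(x_0:x_1)=\pi(P_v)$;
\item $C_{t_v}(\bbQ_v)\neq\emptyset$ for all $v$, where $t_v=\Nm\xi_v$.
\end{itemize}
We start from an admissible id\`ele with $\xi_v=1$ outside $\Sigma_0$, which exists by Lemma \ref{local}. For an admissible $\xi$, let $U_W\subset H^1(\bbQ,W)$ be the finite group defined by the conditions $L_v(W,t_v)$ at all places. Note that $\alpha_g\in U_M$.

Put $W^+=M$ unless $M\cong\mu_3$, in which case put $W^+=M^*$. Let $W^-=(W^+)^*$. Then $W^+\not\cong\mu_3$, and $\varepsilon=1$ if and only if $W^+$ is trivial. Say that a subspace of $H^1(\bbQ,W)$ has \emph{the right parity} if its dimension is odd for $W=M$ and even for $W=M^*$.

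\subsection{Auxiliary primes}
An \emph{auxiliary prime} is a prime $p\notin\Sigma_0$ which splits completely in $N_0$. If $D$ is not a cube in $N_0$, we also require that $D$ is not a cube modulo $p$. To \emph{insert} such a prime is to replace $\xi_p=1$ by $x-\theta$, where $x\in\bbZ_p$ and $t_p=f(x,1)$ has valuation one. By Hensel's lemma, we can prescribe both $t_p$ and the root of $f$ to which $x$ reduces. Since $g$ has a root in $\bbQ_p$, the id\`ele remains admissible.

\begin{lemma}\label{prepare}
After inserting a suitable finite set $T$ of auxiliary primes, the following hold.
\begin{enumerate}
\item Every class in $U_W$ which is unramified at all $p\in T$ lies in $Z_W$.
\item $U_{W^-}$ has the right parity, and $\dim U_{W^+}\ge5$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements of $\Gamma_{N_0}$ allowed as Frobenius elements of auxiliary primes form either the whole group or the complement of a proper subgroup. So they generate $\Gamma_{N_0}$. By Lemma \ref{independence} and Chebotarev's theorem, there is a non-empty finite set of auxiliary primes such that any class in the initial groups $U_W$ which is trivial at all of them lies in $Z_W$. Insert these primes. By Lemma \ref{local}, a class in the new $U_W$ which is unramified at the inserted primes is trivial there. It therefore lies in the initial $U_W$, and hence in $Z_W$. This proves (1), and the argument remains valid after further insertions.

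For (2), it suffices to show that one more insertion can raise the dimensions of $U_M$ and $U_{M^*}$ by exactly one each. We claim that there is a new auxiliary prime $p$ at which both groups are locally trivial. If $D$ is a cube in $N_0$, this is clear. Otherwise $D$ is a non-trivial unramified class at an inserted prime, where $\alpha_f$ and $\alpha_g$ are trivial. So if $W\cong\mu_3$, then $D\notin U_W+Z_W$ by Lemma \ref{local}. Lemma \ref{independence} now gives an element of $\Gamma_{N_0}$ on which $U_M$ and $U_{M^*}$ vanish and the class of $D$ does not. This proves the claim.

By \eqref{PT}, $U_W$ has codimension one in $U_W^{\{p\}}$, and the image of the latter group in the plane $H^1(\bbQ_p,W)$ is a ramified line. By reciprocity, the lines for $M$ and $M^*$ annihilate each other. By Lemma \ref{local}, we can choose $t_p$ so that $L_p(M,t_p)$ is the first line. Then $L_p(M^*,t_p)$ is the second, and inserting $p$ replaces each $U_W$ by $U_W^{\{p\}}$.
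\end{proof}

From now on the classes of the $t_v$ modulo cubes do not change, and so neither do the groups $U_W$. Put $V_{W^-}=U_{W^-}$. Let $V_{W^+}\subset U_{W^+}$ be a subspace of least dimension which contains $U_{W^+}\cap Z_{W^+}$ and has the right parity. It has dimension at most $3$, so its codimension $n$ is at least $2$. Put $r=n+\varepsilon$.

As $W^+\not\cong\mu_3$ and $[F:\bbQ]$ is odd, there is $c_0\in\Gal(N_0/F)$ of order $2$ acting trivially on $W^+$ and non-trivially on $\mu_3$. It fixes a root of $g$. We can arrange that
\begin{equation}\label{base}
c_0^r\rec\xi=1\quad\text{in }\Gal(N_0/F)^{\rm ab}.
\end{equation}
Indeed, the characters of this group are generated by those of $\bbQ(\zeta_3,\sqrt{\Delta_f},\sqrt{\Delta_g})/\bbQ$, together with $\alpha_g$ if $M=\bbZ/3$. In the latter case, solubility of $C_{t_v}$ shows that $t_v\,g(1,0)$ is a local norm from the cyclic cubic field of $g$ for every $v$. Hence $\alpha_g(\rec\xi)=0$ by reciprocity. The quadratic characters are adjusted by putting $\xi_{p_0}=p_0$ at one new prime $p_0$ with suitable Frobenius element. This gives $t_{p_0}=p_0^3$, a cube.

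\subsection{The pairings with $\alpha_f$}
Choose a basis of each $V_W$ which extends a basis of $V_W\cap Z_W$ taken from $\{\alpha_f,\alpha_g\}$ and which contains $\alpha_f$ if $\alpha_f\in V_W$. Represent it by cocycles, and for each pair $\beta,\beta'$ in the basis choose $\gamma_{\beta,\beta'}$ with coboundary $\beta\cup\beta'$. Let $N$ be the compositum of $N_0$ and the fields cut out by these cocycles and cochains. It is Galois over $\bbQ$, and $H=\Gal(N/N_0)$ is a $3$-group. Let $G=\Gal(N/F)$. Let $\Sigma$ consist of $\Sigma_0$, the primes ramified in $N$ and the primes with $\xi_v\ne1$.

Suppose that $\alpha_f\in V_W$ for some $W$. Let $\beta_1,\dots,\beta_s$ be the basis elements of $V_W$ outside $Z_W$. With $J_v$ as in Proposition \ref{variation} for the pair $\alpha_f,\beta_j$, put
\[\ell_j=\sum_{v\in\Sigma}J_v(t_v)-\gamma_{\alpha_f,\beta_j}(\rec\xi).\]
Since $W\cong M_f$, the number $D$ is a square in $\bbQ(\zeta_3)$. As $(f,g)$ is not special, $D$ is not a cube modulo any $p\in T$. At each such $p$ we may change the root used in $\xi_p$ while keeping $t_p$. This does not affect \eqref{base}. By Lemma \ref{prepare}(1), the vectors in $\bbF_3^T$ recording the ramification of $\beta_1,\dots,\beta_s$ are linearly independent. So by Lemma \ref{roots}, these changes can give $(\ell_1,\dots,\ell_s)$ any value. We arrange that, for all $j$,
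\begin{equation}\label{row}
\ell_j=\begin{cases}0&\text{if }W=M\text{ and }\alpha_f=\pm\alpha_g,\\1&\text{otherwise.}\end{cases}
\end{equation}
In the second case $s\ge1$, because $V_W$ has the right parity. This is the only step which uses the hypothesis that $(f,g)$ is not special.

\subsection{Choice of the fibre}
Lift $c_0$ to an element $c\in G$ of $2$-power order.

\begin{lemma}\label{Frobenius}
There are $\sigma_1,\dots,\sigma_r\in Hc$ satisfying \eqref{reciprocity} such that the evaluations at $\sigma_1,\dots,\sigma_n$ have common kernel $V_{W^+}$ in $U_{W^+}$, provided $N$ is first enlarged so that all of $U_{W^+}$ factors through it.
\end{lemma}

We make this enlargement, which keeps $H$ a $3$-group and $N$ unramified outside $\Sigma$, and we lift $c$ accordingly.

\begin{proof}
Elements of $Hc$ act trivially on $W^+$, so evaluation makes sense, and all classes vanish at $c$. By Lemma \ref{independence}, we can choose $\sigma_i=h_ic$ for $i\le n$ with the required common kernel. If $\varepsilon=1$, put $\sigma_r=c$ for the moment. By \eqref{base}, the left side of \eqref{reciprocity} is the image of $h^{-1}$ for some $h\in H$.

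If $\varepsilon=1$, replace $\sigma_r$ by $hc$. If $\varepsilon=0$, some $\iota\in G$ acts on $W^+$ by $-1$. Put $h'=(h\iota h\iota^{-1})^k$, where $2k\equiv1\pmod{\#H}$. Then $h'$ has the same image as $h$ in $G^{\rm ab}$, and $U_{W^+}$ vanishes at $h'$. Replace $\sigma_r$ by $h'\sigma_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:precise}]
Apply Theorem \ref{thm:values} to $(\xi_v)_{v\in\Sigma}$ and $\sigma_1,\dots,\sigma_r$, and put $t=f(x_0,x_1)$. Then $t$ has the class of $t_v$ for all $v\in\Sigma$. Outside $\Sigma$ it has valuation one at primes $q_1,\dots,q_r$, with Frobenius elements $\sigma_i$, and is a unit elsewhere. Each $\sigma_i$ fixes a root of $g$. So $C_t$ is everywhere locally soluble, and it has points close to $P_v$ for $v\in\Sigma_0$.

Over $\bbQ_{q_i}$ we have $W^+\cong\bbZ/3$ and $W^-\cong\mu_3$, and $q_i\equiv2\pmod3$. By Lemma \ref{local}, the local condition at $q_i$ is zero for $W^+$ and is the whole group for $W^-$. Thus $\Sel_{W^+}(t)$ is the kernel of the evaluation map $U_{W^+}\to(W^+)^r$. By \eqref{PT}, $\Sel_{W^-}(t)/U_{W^-}$ is dual to the cokernel of this map, whose rank is at least $n$. If $\varepsilon=1$, then $\Sel_{W^-}(t)$ contains the class $\Delta_gt$, which comes from a rational torsion point and is ramified at $q_1$. So the rank is exactly $n$ in both cases, and
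\[\Sel_{W^+}(t)=V_{W^+},\qquad\Sel_{W^-}(t)=\begin{cases}V_{W^-}&\text{if }\varepsilon=0,\\V_{W^-}\oplus\langle\Delta_gt\rangle&\text{if }\varepsilon=1.\end{cases}\]
The torsion class lies in the radical. By Proposition \ref{criterion}, it remains to arrange that
\begin{equation}\label{goal}
\langle\ ,\ \rangle_t\text{ has radical }\langle\alpha_g\rangle\text{ on }V_M\text{ and is non-degenerate on }V_{M^*}.
\end{equation}

Let $H_1=\Gal(N/N_1)$ and $u\in[H_1,H_1]$. Then $u\in H$, its image in $G^{\rm ab}$ is trivial, and all our cocycles vanish at $u$. So we may repeat the construction with $u\sigma_1$ in place of $\sigma_1$. By Proposition \ref{variation}, this changes $\langle\beta,\beta'\rangle_t$ by $\gamma_{\beta,\beta'}(u)$. By \eqref{commutator} and Lemma \ref{independence} for $N_1$, we can in this way add arbitrary alternating forms on the two spaces $V_W$, subject to one restriction: if $\alpha_f\in V_W$, the functional $\langle\alpha_f,\cdot\rangle_t$ does not change. Both $V_M/\langle\alpha_g\rangle$ and $V_{M^*}$ have even dimension. If $\alpha_f$ lies in neither $V_W$, we can therefore achieve \eqref{goal}.

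Suppose that $\alpha_f\in V_W$. The cocycle $\alpha_f$ vanishes on $G$. So Proposition \ref{variation} and \eqref{reciprocity} give
\[\langle\alpha_f,\beta_j\rangle_t=\sum_{v\in\Sigma}J_v(t_v)+\sum_{i=1}^r\gamma_{\alpha_f,\beta_j}(\sigma_i)=\ell_j.\]
If $W=M$ and $\alpha_f=\pm\alpha_g$, then $\alpha_g$ is in the radical by \eqref{row}, and again we can achieve \eqref{goal}. Otherwise the functional $\langle\alpha_f,\cdot\rangle_t$ is non-zero. If $W=M$, it vanishes at $\alpha_g$. Indeed, the hypotheses of Proposition \ref{class} then hold, and $C_t$ has an adelic point orthogonal to $\cA$, so we can apply \eqref{Manin}.

We thus have an even-dimensional space, namely $V_M/\langle\alpha_g\rangle$ or $V_{M^*}$, with a non-zero vector $\alpha_f$ and a non-zero functional vanishing on it. Some non-degenerate alternating form has this functional as its pairing with $\alpha_f$. Hence \eqref{goal} holds for a suitable $u$.
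\end{proof}

\section{Special cases and examples}\label{examples}

\begin{proof}[Proof of Theorem \ref{thm:HP}]
In both cases $\cA=0$. By Theorem \ref{thm:precise}, we need only consider special pairs with isomorphic cubic fields. If $M\not\cong\mu_3$, then $W^+=M$ and $V_M=\langle\alpha_g\rangle$ in Section \ref{points}. So $s=0$, condition \eqref{row} is empty, and the proof of Theorem \ref{thm:precise} applies unchanged.

If $M\cong\mu_3$, then $F=\bbQ(\sqrt[3]b)$ for some $b\in\bbQ^\times$. Any two generators of a cubic field are related by a fractional linear transformation over $\bbQ$. So $X$ has an equation $z^3=e(x^3-b)(y^3-b)$, and $D\equiv eb$ modulo cubes. As the pair is special, $e$ is a power of $b$ modulo cubes. Then $X$ has a rational point with $x,y\in\{0,\infty\}$.
\end{proof}

\begin{example}
For the diagonal surface $z^3=(ax^3+b)(cy^3+d)$ we have $D=(27abcd)^2$. Suppose that $abcd$ does not lie in the subgroup of $\bbQ^\times/\bbQ^{\times3}$ generated by $a/b$ and $c/d$. Then the surface has a rational point if and only if its Brauer--Manin set is non-empty.
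\end{example}

\begin{proof}[Proof of Theorem \ref{thm:failure}]
Put $b=17\cdot53$ and $d=17\cdot53^2$, and let $f=x_0^3-bx_1^3$ and $g=y_0^3-dy_1^3$. Then $M=\mu_3$, and we may take $\alpha_f=b$ and $\alpha_g=d$. Since $17\equiv53\equiv-1\pmod9$, we have $\alpha_f=\pm\alpha_g$ locally at $\infty$, $2$, $3$, $17$ and $53$. The curve $C_1$ has a rational point with $y_1=0$. It follows that $\alpha_f,\alpha_g\in\Sel_M(1)$ and that $\langle\alpha_f,\alpha_g\rangle_1=0$.

Choose $\gamma$ and $\Sigma$ for this pair as in Proposition \ref{variation}. The classes $b$ and $d$ are independent over $\bbQ(\zeta_3)$. By \eqref{commutator}, there is a commutator $u\in\Gamma_{\bbQ(\zeta_3)}$ with $\gamma(u)\ne0$. Let $p\notin\Sigma$ have Frobenius element $u$ in a Galois extension through which $\alpha_f,\alpha_g,\gamma$ factor and which contains a sufficiently large cyclotomic field. These primes have positive density. They split completely in $N_0$, and they are cubes in $\bbQ_v$ for all $v\in\Sigma$. Therefore $\alpha_f,\alpha_g\in\Sel_M(p)$, and Proposition \ref{variation} gives
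\[\langle\alpha_f,\alpha_g\rangle_p=\langle\alpha_f,\alpha_g\rangle_1+\gamma(u)\ne0.\]

Let $X_p$ be the surface attached to $(f,pg)$, with its class $\cA$. The fibre over $x=\infty$ is $C_p$, which is everywhere locally soluble. By \eqref{Manin}, no adelic point of this fibre is orthogonal to $\cA$. On the other hand, the evaluation of $\cA$ is constant at every place. At $\infty,2,3,17,53$ and $p$ this follows from Proposition \ref{class}(2). At the other primes it holds because $\cA$ is algebraic and the K3 surface $X_p$ has good reduction \cite[\S2]{CTS13}. So no adelic point of $X_p$ is orthogonal to $\cA$.
\end{proof}

\begin{remark}\label{rem:special}
The special pairs are related to the transcendental classes of \cite{Newton}. The Jacobians of $z^3=t^{-1}f$ and $z^3=tg$ are $y^2=x^3+16\delta_i$ with $\delta_1\delta_2=D$. If $D$ is a sixth power, their $3$-torsion modules are isomorphic for every $t$, by a map which is conjugate-linear over $\bbZ[\zeta_3]$. By \cite{SZ}, this gives a transcendental Brauer class on their product. For $\delta_1=\delta_2$ one recovers Newton's curves $y^2=x^3+2c^3$. For a special pair the constants $c_p$ of Lemma \ref{roots} vanish, so our argument no longer removes $\alpha_f$ from the radical of the Cassels--Tate pairing. We leave open the special pairs not covered by Theorem \ref{thm:HP}.
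\end{remark}

\end{document}
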